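\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\T}{{\mathbb T}}
\newcommand{\Hx}{{\mathbb H}}

\begin{document}
\title{{\LARGE\sf Cardy's Formula for Majority Dynamics and other Dependent Percolation Models}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove Cardy's formula for two percolation models produced by majority dynamics from a uniformly random initial state. The first is the cellular automaton on the triangular lattice in which a spin flips when at least four of its six neighbors disagree with it, at any finite time. The second is the final state of the continuous time zero-temperature Ising model on the hexagonal lattice. Both results follow from a universality theorem for monotone, symmetric, finite range functions of independent variables. The dependence need not be weak, and its range may grow like any power less than one of the size of the domain.
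\end{abstract}

\section{Introduction}
Critical planar percolation is expected to have a conformally invariant scaling limit that does not depend on the microscopic rules. The best known prediction of this kind is Cardy's formula for crossing probabilities \cite{cardy}, which Smirnov \cite{smirnov} proved for independent site percolation on the triangular lattice $\T$.

Camia, Newman and Sidoravicius \cite{cns} extended the formula to the zero-temperature Domany automaton; see also \cite{cns2,cn,camia}. That automaton preserves the macroscopic crossings of an independent configuration, so Smirnov's theorem can be transferred to it. Two natural models discussed in \cite{cns} have no known coupling of this kind. One is the majority rule on $\T$, posed there as an open problem. The other is the zero-temperature Ising model with Poisson clocks on the hexagonal lattice $\Hx$, whose final state Howard and Newman \cite{hn} placed in the percolation universality class on numerical grounds.

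Cardy's formula has since been obtained for some special correlated models with a color switching identity \cite{cl}, and a recent preprint \cite{openai} gives a proof for Voronoi percolation. Feng \cite{feng} describes a related heuristic for the high-temperature Ising model. In the last two cases the colors are, given an environment, independent fair coins on a planar graph. We know of no such representation for majority dynamics.

In this paper we prove Cardy's formula for the majority rule at all finite times and for the model of Howard and Newman. Both are deduced from a theorem that uses only monotonicity, symmetry and independence at a distance.

Our observable is that of Khristoforov and Smirnov \cite{ks}. The overall plan comes from \cite{openai}: an orthogonality relation for sums indexed by a loop and a complementary component, smallness of closed sums by stationarity, and the closing of open arcs by two-color corridors. Threefold rotations are used for a similar purpose in \cite{feng}, and the inequality behind Lemma \ref{arms} adapts arguments of Garban \cite[Appendix B]{ss} and of van den Berg and Nolin \cite{bn}. The work here is to carry out this plan without independent colors, a Markov property or finite energy. We switch the underlying variables instead of the colors, and we replace lattice identities by identities in annuli crossed by exactly three interfaces. These first give information at a single scale, which we then transfer to all larger scales.

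\section{Definition of the models and results}
Let $D$ be a simple polygon with distinct boundary points $a_0,a_*,a_1,a_2$ in counterclockwise order. Let $\eta\in(0,1)$ be the image of $a_*$ under the conformal map to the upper half-plane sending $a_0,a_1,a_2$ to $0,1,\infty$. For spins on a lattice of mesh $\delta$, a \emph{plus-crossing} of $D$ is a path of $+1$ spins in $D$ whose ends are within $\delta$ of the arcs $[a_0,a_*]$ and $[a_1,a_2]$. Cardy's function is
\[
F_C(\eta)=\frac{\Gamma(\frac23)}{\Gamma(\frac43)\Gamma(\frac13)}\,\eta^{1/3}\,
{}_2F_1\Big(\frac13,\frac23;\frac43;\eta\Big).
\]

In the first model the spins $\sigma^0$ on $\T$ are independent and fair. At times $n=1,2,\dots$, all spins that disagree with at least four neighbors flip simultaneously.

\begin{theorem}\label{maj}
Let $\beta\in(0,1)$ and $0\le n(\delta)\le\delta^{-\beta}$. The probability that $\sigma^{n(\delta)}$ on $\delta\T$ has a plus-crossing of $D$ tends to $F_C(\eta)$ as $\delta\to0$. In particular this holds at every fixed time.
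\end{theorem}

In the second model the initial spins on $\Hx$ are independent and fair. Each site adopts the majority sign of its three neighbors at the rings of its own rate one Poisson clock. The final state $\sigma^\infty$ exists almost surely \cite{nns}.

\begin{theorem}\label{hex}
Let $3\log(1/\delta)\le t(\delta)\le\infty$. The probability that $\sigma^{t(\delta)}$ on $\delta\Hx$ has a plus-crossing of $D$ tends to $F_C(\eta)$ as $\delta\to0$. In particular this holds for $\sigma^\infty$.
\end{theorem}

For the general result, let $\T_0$ be either $\T$ or its triangular sublattice of index three. Let $\omega=(\omega_u)_{u\in\T}$ be i.i.d., with values in a Polish space with a closed partial order. We assume that the law of $\omega_u$ is positively associated and is preserved by an order-reversing involution $\omega_u\mapsto\bar\omega_u$. A \emph{block model} of range $R$ is a map $\omega\mapsto\sigma\in\{-1,+1\}^\T$ such that:
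\begin{itemize}
\item $\sigma$ is increasing in $\omega$, and $\sigma(\bar\omega)=-\sigma(\omega)$;
\item the map commutes with all isometries of $\T_0$;
\item $\sigma_u$ depends only on the $\omega_v$ with $|v-u|\le R$.
\end{itemize}

\begin{theorem}\label{block}
Let $\beta\in(0,1)$. For each $\delta$ take any block model of range at most $\delta^{-\beta}$ and place it on $\delta\T$. The probability of a plus-crossing of $D$ tends to $F_C(\eta)$ as $\delta\to0$.
\end{theorem}

\begin{remark}
Theorem \ref{maj} does not cover letting $n\to\infty$ before $\delta\to0$. The Domany automaton has only threefold symmetry, so it is not itself a block model.
\end{remark}

\section{Proof of Theorem \ref{block}}
We work on $\delta\T$ and put $\rho=\delta^{1-\beta}+10\delta$, $\tau=e^{2\pi i/3}$ and $\zeta=e^{\pi i/3}$. Constants $c,C$ do not depend on $\delta$ or on the model. Unless stated otherwise, $o(1)$ and ``w.h.p.'' refer to $\delta\to0$ with all other lengths fixed. We write $B(z,r)$ for a disc, $A(z;r,R)$ for an annulus, and $K^\rho$ for the closed $\rho$-neighborhood of a set $K$.

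\subsection{Walls and arm estimates}
Give each hexagonal cell the sign of its site. The edges between cells of opposite signs form disjoint simple curves, the \emph{walls}. Whether a curve $K$ is part of a wall is decided by $\omega$ on $K^\rho$. A \emph{chord} of a disc is a wall arc in it with both ends on its boundary. Let $N(z;r,R)$ be the number of wall arcs crossing $A(z;r,R)$.

We use the following box-crossing estimate: \emph{there is a universal $c>0$ such that in every block model a $2h\times h$ rectangle, $h\ge100\delta$, is crossed lengthwise by a plus path with probability at least $c$.} A symmetric lattice rhombus is crossed with probability $1/2$, so this is the Russo--Seymour--Welsh theorem for invariant positively associated measures \cite{kt}. That theorem is written for the symmetries of ${\mathbb Z}^2$; we use its version for those of $\T$, as in \cite{tv}. By independence, for $r\ge\rho$,
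\begin{equation}\label{onearm}
P(\text{a wall or a path of constant sign crosses }A(z;r,R))\le C(r/R)^c .
\end{equation}
In particular all walls are loops.

We often modify $\omega$ by \emph{painting} a set $E$ plus at a resolution $h\gg\rho$. Take a square grid of spacing $h/100$ and all its $2\times1$ rectangles containing a square that meets $E$. For each rectangle, the law of $\omega$ conditioned on a lengthwise plus path dominates the original law. Strassen's theorem \cite{kko} gives a Markov kernel that carries the original law to the conditioned one and only raises variables within $\rho$ of the rectangle. Apply these kernels in a bounded number of periodic rounds, using well separated rectangles in each round. Painting minus is symmetric. We use three properties.
\begin{itemize}
\item[(P1)] Spins only increase, and nothing changes farther than $h$ from $E$. Every curve in $E$ is afterwards followed within $h/10$ by a plus path.
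\item[(P2)] The new field has dependence range $Ch$. Its density is at most $C^n$ if $n$ rectangles are used, and is bounded on discs of radius $O(h)$. Hence, if on an event $A$ one of boundedly many paintings with bounded $n$ surely produces $A'$, then $P(A')\ge cP(A)$. This also holds conditionally on untouched variables.
\item[(P3)] Let $\Gamma$ be a union of wall arcs and $I$ a curve not crossing it. To \emph{seal} $I$ is to paint plus its points at distance at least $3h$ from $\Gamma$. Then $I$ can be deformed by at most $h$, without crossing $\Gamma$, into a curve that is plus except within $5h$ of $\Gamma$. Suppose a minus path crosses this curve at $w$ and leaves $B(w,R)$, that $\Gamma$ crosses $A(w;6h,R)$ twice, and that $N(w;6h,R)\le2$ before painting. The path was already minus before painting. By duality it was then joined to the minus side of $\Gamma$, inside the annulus and without crossing a wall.
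\end{itemize}

\begin{lemma}\label{arms}
For $\rho^{1/2}\le r\le R$ and $k\ge1$,
\[
E\,N(z;r,2r)^k\le C_k,\qquad P(N(z;r,R)\ge3)\le C(r/R)^{1+c}.
\]
\end{lemma}

\begin{proof}
Take the center to be $0$ and let $2\rho\le r\le R/100$. Put $N'=1+N(0;3R,4R)$. Let $Z\le N'$ be the number of plus clusters of $B(0,4R)$ that cross $A(0;3R,4R)$. Raising $\omega$ in $B(0,2.5R)$ can only merge these clusters.

For $x\in B(0,2R)$, let $2n_x$ be the number of wall crossings from $B(x,r)$ to $\partial B(0,4R)$. Let $\xi_x$ be the indicator of a minus circuit in $A(x;r,2r)$ less that of a plus circuit. Couple $\omega^-\le\omega\le\omega^+$, equal outside $B(x,3r)$, with $\omega^\pm$ conditioned on a circuit of sign $\pm$. The outer ends of the $n_x$ plus arms of $\omega$ lie in one cluster of $\omega^+$ and in distinct clusters of $\omega^-$. So for $G=(N')^{k-1}$,
\[
E[GZ\xi_x]\ge c\,E[G(n_x-1)_+].
\]
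Let $Y_x$ indicate that a wall joins $B(x,4r)$ to $\partial B(0,2.2R)$. If $Y_x=0$, a circuit of constant sign shields $B(x,4r)$. Since $E\xi_x=0$, we may therefore replace $\xi_x$ above by $\xi_xY_x$.

The variables $\xi_xY_x$ and $\xi_yY_y$ are orthogonal when $|x-y|\ge10r$. Indeed, let a prime require the wall to avoid the other disc. Then $Y_xY_y=Y_x'Y_y+Y_xY_y'-Y_x'Y_y'$, and each term is independent of $\omega$ in one of $B(x,3r)$, $B(y,3r)$. Also, all the $\xi_xY_x$ together are independent of $N'$. Sum over a grid of spacing about $r/2$, split into boundedly many sparse classes, and use (\ref{onearm}):
\begin{equation}\label{infl}
\sum_xE[G(n_x-1)_+]\le C(R/r)^{1-c}E(N')^k .
\end{equation}

Each crossing of $A(0;R,4R)$ meets at least $cR/r$ of the discs $B(x,r)$. Thus $\sum_x(n_x-1)_+\ge c(R/r)N(0;R,4R)-C(R/r)^2$. Moreover $N'-1$ is at least $N(0;R,4R)$ and at most a sum of boundedly many terms $N(z;R/10,4R/10)$. With $r=\varepsilon R$, (\ref{infl}) and Young's inequality show that $u(R)=\sup_zE\,N(z;R,4R)^k$ satisfies
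\[
u(R)\le C_\varepsilon+C\varepsilon^c\,u(R/10),\qquad R\ge2\rho/\varepsilon .
\]
At the smallest such scales $u\le\delta^{-2k}$, and there are $c\log(1/\delta)$ steps from there to $\rho^{1/2}$. Choosing $\varepsilon$ small gives the moment bound, for any fixed ratio of radii by a covering. The second bound follows from (\ref{infl}) with $k=1$ and translation invariance.
\end{proof}

For a segment or circle of length $l\ge r$, a union bound now gives
\begin{equation}\label{line}
P(N(w;r,R)\ge3\text{ for some }w\text{ within }r\text{ of it})\le C(l/R)(r/R)^c .
\end{equation}
Call $A(z;r,R)$ \emph{simple} if $N(z;r,t)\le2$ and $N(z;4t,R)\le2$ for some $t\in[2r,R/8]$. An annulus containing a concentric simple annulus is simple.

\begin{lemma}\label{simple}
Let $r\ge\rho^{1/2}$.

(a) The probability that $A(w;r,R)$ is not simple for some $w\in B(z,r)$ is at most $C(r/R)^{1+c}$.

(b) Let the points $z_j$ be $r/20$-separated and lie in a set of diameter $R$. If $Y_j$ depends only on $\omega$ in $B(z_j,0.9r)$, then
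\[
\Big\|\sum_jY_j\,1\{A(z_j;r,R)\text{ is not simple}\}\Big\|_2\le C(R/r)^{1-c}\max_j\|Y_j\|_2 .
\]

(c) Let $A(z;r,R)$ be simple, and let a loop $L$ meet $B(z,r)$ and leave $B(z,R)$. Then $L\cap B(z,4t)$ lies in the unique chord $\gamma$ of $B(z,R)$ that meets $B(z,r)$. Points of $B(z,r)$ that can be joined off $L^\rho$ can be joined in $B(z,2t)\setminus\gamma^\rho$. Two paths that cross the annulus off $L^\rho$, on the same side of $L$, can be joined in the annulus off $L^\rho$.
\end{lemma}

\begin{proof}
(a) Let $t$ be the first of $2r,4r,\dots$ with $N(w;r,t)\le2$ or $t>R/8$. If the annulus is not simple, both $A(w;r,t/2)$ and $A(w;4t,R)$ have at least three crossings, annuli of bounded ratio being ignored. Recenter at $z$, use independence and Lemma \ref{arms}, and sum over $t$.

(b) Expand the square. For two points at distance $d\ge100r$, the annuli $A(z_j;r,d/3)$, $A(z_k;r,d/3)$ and $A(z_j;2d,R)$ are independent of each other and of $Y_j,Y_k$. The resulting factors $C(r/d)^{2+2c}(d/R)^{1+c}$ sum to $C(R/r)^{2-2c}$. Closer pairs contribute less.

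(c) The first statement is immediate. For the second, an excursion of a path from $B(z,r)$ divides the exterior of this disc into two regions. Only one excursion of $L$ reaches radius $t$, so one region contains no point of $L$ beyond that radius. Shortcut the path along $\partial B(z,2t)$ in that region.

For the third, the two crossings of $L$ cut the annulus into two sectors. The other arcs of $L$ in it stay within radius $t$ or beyond radius $4t$. Arcs of $\partial B(z,2t)$ therefore join each crossing path to the sides of its sector, and join any two paths in one sector, without meeting those other arcs. Thus paths on the same side of $L$ are in the same sector and can be joined.

In both constructions the new arcs avoid $L^\rho$, because a segment of length $\rho$ from them to $L$ would cross one of the given paths.
\end{proof}

\begin{lemma}\label{squeeze}
(a) Fix a segment and $h\le\theta/100$. With probability at least $1-Ch/\theta^2$, for every $w$ on the segment, each chord of $B(w,\theta)$ meeting $B(w,h)$ reaches distance more than $h$ from the line of the segment on both sides.

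(b) Fix a disc $\Omega$, and let $\Omega'$ be the concentric disc of half the radius. W.h.p.\ no segment in $\Omega'$ of length at most $3\rho$ joins two chords of $\Omega$ that are separated by a third chord.
\end{lemma}

\begin{proof}
(a) An offending chord contains a chord of one of $O(1/\theta)$ fixed discs of radius $\theta/2$, which meets the concentric disc of radius $\theta/4$ and has an extreme height within $h$ of the line. Translate such a disc by lattice vectors of length at most $\theta/100$. The law of its chords, relative to the disc, does not change, and each chord offends for a fraction $O(h/\theta)$ of the translations. By Lemma \ref{arms} each disc can be placed so that its probability is $O(h/\theta)$.

(b) Fix two starting edges on $\partial\Omega$. Explore the chord $\gamma_1$ from the first. Explore the chord $\gamma_2$ from the second until it is first joined to $\gamma_1$ by a segment $I_0\subset\Omega'$ of length at most $3\rho$. Let $\Gamma$ be the union of the explored curves, and let $\mathcal F$ record $\omega$ on $\Gamma^\rho$. The explored part of $\gamma_2$ and $I_0$ divide one side of $\gamma_1$ into two Jordan domains. One of them, $V$, sees only one sign along $\Gamma$, say plus. A chord separating $\gamma_1$ from $\gamma_2$ would give a minus path in $V$ from $I_0$ to $\partial\Omega$.

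Let $r_j=4^j\rho^{1/4}$ for $1\le j\le n$, where $r_n$ is about a tenth of the radius of $\Omega'$. For $y$ in a $\rho^{1/4}$-net of $\Omega'$, let $\mathcal N_j(y)$ be the event that $N(w;6\varepsilon r_j,r_j/10)\le2$ for all $w$ within $\varepsilon r_j$ of $\partial B(y,r_j)$. These events are independent in $j$, and by (\ref{line}) each fails with probability at most $C\varepsilon^c$. There are $O(16^n)$ net points. So for a small fixed $\varepsilon$, the event $\mathcal N$ that at least $n/2$ of them hold for every $y$ has probability $1-o(1)$.

Take $y$ nearest to $I_0$. Some arc $I_j$ of $\partial B(y,r_j)$ is a crosscut of $V$ separating $I_0$ from $\partial\Omega$. Let $G_j$ be the event that a minus path in $V\cap A(y;0.7r_j,1.4r_j)$ joins boundary points of this annulus on opposite sides of $I_j$. The $G_j$ are independent given $\mathcal F$, and a separating chord forces all of them. On $\mathcal N_j(y)$, sealing $I_j$ at resolution $\varepsilon r_j$ destroys $G_j$, by (P3). Hence $P(G_j^c\mid\mathcal F)\ge cP(\mathcal N_j(y)\mid\mathcal F)$, and
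\[
P\big(\textstyle\bigcap_jG_j\mid\mathcal F\big)\le e^{-cn}+2P(\mathcal N^c\mid\mathcal F).
\]
At most $N^2$ pairs of starting edges produce a segment $I_0$, where $N$ counts the wall crossings of $\Omega\setminus\Omega'$. The total probability is thus at most $E[N^2(e^{-cn}+2\cdot1_{\mathcal N^c})]=o(1)$.
\end{proof}

\subsection{Defects}
A \emph{cut} $\kappa$ is a path of cell edges from $x$ to $y$, where $y$ may be $\infty$. Given $\kappa$, compute the spin at $u$ after replacing $\omega_v$ by $\bar\omega_v$ whenever the segment from $u$ to $v$, displaced infinitesimally to its left, crosses $\kappa$ an odd number of times. An edge off $\kappa$ is a wall edge if its two spins differ, and an edge on $\kappa$ is one if they agree.

The walls now have an end at each of the \emph{defects} $x,y$. If three wall edges meet at a defect, a random one is declared to end there. A defect that is not a cell vertex is moved to a nearest vertex, with ties broken at random.

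Two cuts with the same ends give the same walls once $\omega$ is reversed on the sites between them. Such a reversal, including the global one, preserves the law of $\omega$; we call it a \emph{gauge transformation}. So the law of the walls depends only on the defects, and in a simply connected region away from them it is the original law. Our substitute for color switching is this observation:
\begin{equation}\label{switch}
\begin{array}{c}\text{if $\kappa$ avoids $K^\rho$, then ``$K$ consists of wall edges''}\\ \text{is the same event with and without the cut.}\end{array}
\end{equation}

Let $P_0$ be the law of the walls in $D$ when the outside cells are minus along $[a_1,a_2]$ and plus elsewhere. There is a wall $L$ from $a_1$ to $a_2$. Let $U_0$ be the component of $D\setminus L^\rho$ at $a_0$.

Adding a cut from $z$ to $a_0$ in $D$, continued to infinity outside $D$, defines a law $P^z_D$. By gauge transformations, using $a_1$ or $a_2$ in the role of $a_0$ gives the same law. Under $P_D^z$ the wall from $z$ ends at some $a_J$, and the other two marked points are joined. Put
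\[
H_j(z)=P_D^z(J=j),\qquad F(z)=\sum_{j=0}^2\tau^jH_j(z).
\]

\begin{lemma}\label{defect}
(a) With one defect at $x$, the probabilities of $N(x;r,R)\ge3$ and of $N(x;r,R)\ge5$ are at most $C(r/R)^c+o(1)$ and $C(r/R)^{1+c}+o(1)$, respectively.

(b) If $z$ is within $\theta$ of the closed arc opposite $a_j$, then $H_j(z)\le C\theta^c$ for small $\delta$.

(c) With defects at $x,y$, w.h.p.\ for every loop $L$ of diameter at least $r$ there is a cut from $x$ to $y$ avoiding $L^\rho$. Under $P_D^z$, w.h.p.\ $J=0$ implies that $z$ is joined to $a_0$ in $D\setminus L^\rho$, where $L$ is the wall from $a_1$ to $a_2$.
\end{lemma}

\begin{proof}
Suppose that $K^\rho$ separates the ends of a curve $\pi$ disjoint from $K$, these ends being far from $K$. Then a closed polygon with vertices in $K$ and sides at most $3\rho$ is crossed by $\pi$ an odd number of times. So is one of its sides, which we call an \emph{odd segment}.

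(a) Let $k=2$ or $4$, and let $\gamma_1,\dots,\gamma_{k+1}$ be crossings. Put $K=\gamma_1\cup\dots\cup\gamma_k$, and extend $\gamma_{k+1}$ radially to a curve $\pi$ from $x$ to $\infty$. An odd segment farther than $\theta$ from the two circles is excluded w.h.p.\ by Lemma \ref{squeeze}(b), applied in finitely many discs. If it is within $\theta$ of a point $w$ on a circle, then $N(w;2\theta,r/4)\ge3$: one crossing comes from $\gamma_{k+1}$, and two from the ends of the segment, which by parity are not joined by $K$ inside $B(w,r/4)$. By (\ref{line}) this is unlikely for small $\theta$.

Thus w.h.p.\ some cut avoids $K^\rho$. Summing (\ref{switch}) over $K$ bounds the probability by $E[N^k;N\ge k]+o(1)$, where $N=N(x;r,R)$ in the original model. Since $N\le N(x;R/2,R)$, which is independent of $N(x;r,R/3)$, Lemma \ref{arms} and (\ref{onearm}) apply.

(b) If $J=j$, two disjoint walls pass within $O(\theta)$ of a boundary point and reach a fixed distance from it. Between them is a path of constant sign made of cells of $D$. Apply (\ref{onearm}).

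(c) Let $\pi$ be the wall ending at the defect. By (a), $L$ is unlikely to come close to a defect, and by (\ref{onearm}) $\pi$ is unlikely to travel very far. Elsewhere odd segments are excluded by Lemma \ref{squeeze}(b).

In $D$ we must also consider odd segments near $\partial D$, including those from $L$ to $\partial D$. Near a corner or a marked point they are unlikely as in (b). Near a side, a piece of $\pi$ locally separates an arc of $L$ from that side. That arc approaches the side without crossing it, which is unlikely by Lemma \ref{squeeze}(a).
\end{proof}

By (c) and (\ref{switch}),
\begin{equation}\label{H0}
H_0(z)=P_0(z\in U_0)+o(1).
\end{equation}

Fix a large power of two $\Lambda$, to be chosen in Section \ref{end}. For a scale $S$ and $s\in[2S/\Lambda,4S/\Lambda]$, let $T_x$ be the event that $N(x;s,S/2)=3$ when there is a defect at $x$. On $T_x$, one crossing $\gamma_x$ is joined to $x$ inside $B(x,S/2)$, and the other two are joined to each other. Let $p(\gamma)$ be the conditional probability that $\gamma_x=\gamma$, given $\omega$ outside $B(x,s-\rho)$.

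\begin{lemma}\label{nondeg}
For each $\varepsilon>0$ there is $p_0>0$ such that, for every $S$ and all small $\delta$, some $s$ satisfies $P(T_x,\ \min_\gamma p(\gamma)<p_0)\le\varepsilon$.
\end{lemma}

\begin{proof}
Take $S=1$ by scaling. The number $N(x;s,1/2)$ is monotone in $s$. By the pigeonhole principle there are $s'<s$, with $s-s'\ge c_\varepsilon$, such that on $T_x$ all three crossings continue to radius $s'$, except with probability $\varepsilon/4$. Follow each inward to its first point on the circle of radius $(s+s')/2$, its \emph{tip}. Choose $h\ll\theta\ll s-s'$. By (\ref{line}), except with probability $\varepsilon/4$, we have $N(w;20h,\theta)\le2$ on this circle. Let $A$ be the part of $T_x$ where both properties hold. On $A$, the $20h$-disc about a tip is visited by no other crossing, and its own crossing stays within $\theta$ of the tip between entering this disc and reaching the tip.

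Label the crossings $\gamma_1,\gamma_2,\gamma_3$ in any way, and run the cut radially through the third tip. Near their tips, the sides of $\gamma_1$ and $\gamma_2$ facing $\gamma_3$ have the same sign, say plus. Paint plus, at resolution $h$, the $10h$-discs about these two tips and an arc between them, lying $5h$ inside the circle and avoiding the cut. This joins the two plus sides by a path that crosses no wall and separates $\gamma_1,\gamma_2$ from $x$. Hence $\gamma_x=\gamma_3$. By (P2), each $p(\gamma)$ is at least $c_\varepsilon$ times the conditional probability of $A$. Markov's inequality finishes the proof.
\end{proof}

\subsection{Sums along loops}
After a dilation by a factor in $[1,2]$, convergent along a subsequence, the mesh of $\delta\T_0$ is a power of two. Fix nested tilings by equilateral \emph{$\ell$-triangles} of dyadic side $\ell$, with vertices in $\delta\T_0$ and a common vertex at $0$. Let $S$ be dyadic. In this subsection and the next, sums over $x$ or $y$ run over centers of $S$-triangles.

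A \emph{weight at scale $S$} consists of a radius $s$ as above and complex numbers $o_x(\gamma)$, attached on $T_x$ to the three crossings, such that:
\begin{itemize}
\item[(W1)] $o_x(\gamma)$ is gauge invariant, depends only on $\omega$ in $A(x;s-\rho,S)$, and $|o_x(\gamma)|\le p(\gamma)$;
\item[(W2)] passing to the next crossing counterclockwise multiplies $o_x$ by $\bar\tau$;
\item[(W3)] $o$ is invariant under translations, and rotating the configuration by $\pi/3$ multiplies it by $\zeta$.
\end{itemize}
Put $g_x=1_{T_x}o_x(\gamma_x)/p(\gamma_x)$, so that $|g_x|\le1$.

Let $L$ be a wall of the model \emph{without} defects, and let $y\notin B(x,S)$. If some cut from $x$ to $y$ avoids $L^\rho$, insert it and set
\[
w_x(L,y)=E\big[g_x\,1\{\text{both crossings other than $\gamma_x$ lie on }L\}\ \big|\ \omega\text{ on }L^\rho\big].
\]
Otherwise set $w_x(L,y)=0$. Since $L$ is connected, the choice of cut does not matter. We have $|w_x(L,y)|\le1$, and $w_x(L,y)=0$ unless $L$ meets $B(x,S)$. Under $P_0$ we define $w_x(L,a_0)$ in the same way, with cuts in $D$.

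Under $P_D^x$, let $T_x^*\subset T_x$ be the event that the three crossings continue outward to $a_0,a_1,a_2$, and call them $\gamma^0,\gamma^1,\gamma^2$ accordingly. Put $\psi_j(x)=E_D^x[o_x(\gamma^j);T_x^*]$.

\begin{lemma}\label{orth}
For $|x-y|\ge3S$, and for $B(x,2S)\subset D$, respectively, and uniformly over weights,
\[
E\sum_Lw_x(L,y)\overline{w_y(L,x)}=o(1),\qquad \psi_0(x)=E_0\,w_x(L,a_0)+o(1).
\]
\end{lemma}

\begin{proof}
Use (\ref{switch}), the conditional independence of the two discs, and Lemma \ref{defect}(c). Up to $o(1)$, the first sum is the expectation of $g_x\bar g_y$ with defects at $x,y$, on the event that the joined pairs of crossings at $x$ and at $y$ lie on one loop. This happens exactly when three walls connect the crossings at $x$ to those at $y$, and $\gamma_x,\gamma_y$ lie on the same one. Condition on $\omega$ outside the two inner discs. The factors $p$ cancel, leaving the sum of $o_x\bar o_y$ over the three walls. Their cyclic orders at $x$ and $y$ are opposite, so by (W2) this sum is a multiple of $1+\bar\tau^2+\bar\tau^4=0$.

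In the same way $E_0w_x(L,a_0)=E_D^x[g_x;T_x^*,\gamma_x=\gamma^0]+o(1)=\psi_0(x)+o(1)$.
\end{proof}

Let $R_x$ be the least dyadic $R$ for which $A(x;S,R)$ is simple. Suppose that $L$ meets $B(x,S)$ and leaves $B(x,R_x)$, and that $y\notin B(x,R_x)$ is joined to $x$ off $L^\rho$. By Lemma \ref{simple}(c), only one chord $\gamma$ of $B(x,R_x)$ matters for $w_x(L,y)$, and the cut can be chosen not to return to $B(x,S)$ after reaching $\partial B(x,R_x)$. Any two such cuts are related in $B(x,S)$ by a gauge transformation that is constant on $\gamma^\rho$. Therefore
\begin{equation}\label{local}
w_x(L,y)=w_x,
\end{equation}
where $w_x$ is determined by $\omega$ in $B(x,R_x+\rho)$. We put $w_x=0$ if there is no such chord, or no cut from $x$ to $\partial B(x,R_x)$ avoiding $\gamma^\rho$.

Consider pairs $\lambda=(L,U)$, where $L$ is a loop and $U$ is a component of the complement of $L^\rho$. Let $d(\lambda)$ be the diameter of $\partial U$. Write $x\in\lambda$ if $x\in U$, $L$ meets $B(x,S)$, and $d(\lambda)>4R_x$. Each $x$ belongs to at most one pair. Define
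\[
Q_\lambda(f)=S\sum_{x\in\lambda}f(x)w_x,\qquad
\mathcal E(f,f')=E\sum_\lambda Q_\lambda(f)\overline{Q_\lambda(f')} .
\]
Sets stand for their indicators. For an $\ell$-triangle $b$ of area $|b|$, put $e(\ell)=\mathcal E(b,b)/|b|$.

We need a local bound on these sums. Let $z$ be the center of $b$ and put $\Delta_b=S\,\#\{x\in b:R_x>\ell\}$. By Lemma \ref{simple}(b), $\|\Delta_b\|_2\le C\ell(S/\ell)^c$. Let
\[
M_b=\Delta_b+\max\sum_{L,U'}\Big|S\sum_{x\in b\cap U',\ {\rm dist}(x,L)\le S,\ R_x\le\ell}w_x\Big| .
\]
Here $L$ runs over loops leaving $B(z,4\ell)$, and $U'$ over the components of $B(z,3\ell)\setminus L^\rho$ that reach $\partial B(z,3\ell)$. The maximum is over all ways of joining the chords of $B(z,4\ell)$ into disjoint loops outside that disc. Thus $M_b$ depends only on $\omega$ in $B(z,5\ell)$, and
\begin{equation}\label{dom}
\sum_{d(\lambda)>10\ell}|Q_\lambda(f_\lambda1_b)|\le M_b
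\end{equation}
whenever $|f_\lambda|\le1$ and $f_\lambda$ is constant on each $U'$. Likewise $|S\sum_{x\in b}w_x(L,a_0)|\le M_b$ if $B(z,5\ell)\subset D$. Put $\mu(\ell)=\|M_b\|_2/\ell$.

\begin{lemma}\label{bounds}
For $\delta$ small depending on $S$, all weights, and $S\le\ell\le\ell'\le1$,
\[
\mu(\ell)\le C,\qquad e(\ell)\le C,\qquad|e(\ell)-e(\ell')|\le C(S/\ell)^c .
\]
If the centers of two $\ell$-triangles are at distance between $30\ell$ and $100$, then $|\mathcal E(b,b')|\le C\ell^2(S/\ell)^c$.
\end{lemma}

\begin{proof}
Let $X=\max_{S\le\ell\le1}\mu(\ell)$, which is finite. For $b,b'$ as in the last statement, compare $\sum_\lambda Q_\lambda(b)\overline{Q_\lambda(b')}$ with
\[
S^2\sum_{x\in b,\,y\in b'}\sum_Lw_x(L,y)\overline{w_y(L,x)} .
\]
By (\ref{local}) the terms with $R_x,R_y\le\ell$ agree. If $R_x>\ell$, note that $w_x(L,y)$ is constant as $y$ ranges over a component $U'$ for $b'$. So the difference is at most $CN(\Delta_bM_{b'}+M_b\Delta_{b'})$, where $N=N(z;6\ell,12\ell)$ bounds the number of relevant loops. The three factors in each product are independent. By Lemma \ref{orth}, for small $\delta$,
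\begin{equation}\label{far}
|\mathcal E(b,b')|\le C\ell^2(S/\ell)^c(1+X).
\end{equation}
Call two $\ell$-triangles close if their centers are less than $30\ell$ apart. Classify the pairs $(x,y)$ by the largest scale at which their triangles are not close. Each pair that is close already at scale $S$ contributes at most $S^2$. Summing (\ref{far}) over scales gives $e(\ell)\le C(1+X)$.

Next divide $b$ into triangles $b'$ of side $\ell/q$, with centers $z'$. The contribution of $b'$ to $M_b$ is always at most $M_{b'}$. Suppose $A(z';6\ell/q,\ell)$ is simple. By Lemma \ref{simple}(c), at most two terms $(L,U')$ involve $b'$. For each, $U'\cap b'=U\cap b'$ for a pair $\lambda$ of the actual configuration with $d(\lambda)>10\ell/q$. The contribution is then at most $2Y_{b'}+3\Delta_{b'}$, where
\[
Y_{b'}^2=\sum_{d(\lambda)>10\ell/q}|Q_\lambda(b')|^2 .
\]
By Lemma \ref{simple}(b), the other triangles contribute at most $Cq^{-c}\mu(\ell/q)$ to $\mu(\ell)$. Fixing $q$ large, we get, for $\ell\ge qS$,
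\begin{equation}\label{rec}
\mu(\ell)\le\tfrac12\mu(\ell/q)+C\|Y_{b'}\|_2/\ell+C(S/\ell)^c .
\end{equation}
For $\ell<qS$, trivially $\mu(\ell)\le C$. Hence $X\le X/2+C\sqrt{1+X}$, and $X\le C$.

Finally take a dyadic $\ell_0\asymp\sqrt{S\ell}$. Pairs that are not close at scale $\ell_0$ contribute $O((S/\ell_0)^c)$ to $e(\ell)$ and $e(\ell')$. By (W3), the close pairs contribute the same amount to both, up to a boundary term $O(\ell_0/\ell)$.
\end{proof}

\subsection{The sums vanish on large loops}
\begin{lemma}\label{vanish}
For every dyadic $\ell\le1$, we have $\lim_{S\to0}\limsup_{\delta\to0}\sup\mu(\ell)=0$, where the supremum is over weights at scale $S$.
\end{lemma}

\begin{proof}
Take a sequence of weights with $S\to0$, and with $\delta\to0$ so fast that the $o(1)$ errors above are negligible at all the scales used below. It suffices to find a subsequence on which $\mu(\ell)\to0$.

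\medskip\noindent\emph{Step 1: a scale at which closed sums are small.}
Let $m(\ell_1)$ be the mean per unit area of $\sum_{d(\lambda)\le\ell_1}|Q_\lambda(1)|^2$, each pair being counted at a uniform point of $\partial U$. Let $e_{>\ell_1}(\ell)$ be the part of $e(\ell)$ coming from $d(\lambda)>\ell_1$. A pair with $d(\lambda)\le\ell_1$ involves boundedly many $\ell_1$-triangles. Applying Cauchy--Schwarz and $e(\ell_1)\le C$ to such pairs near $\partial b$ gives
\begin{equation}\label{mass}
e(\ell)=m(\ell_1)+e_{>\ell_1}(\ell)+O(\ell_1/\ell),\qquad S\le\ell_1\le\ell\le1 .
\end{equation}
So the increasing function $m$ is bounded. Since the number of scales diverges, we can choose a dyadic $\ell_*$ with $S\ll\ell_*\ll1$ such that $m(K\ell_*)-m(\ell_*/K)\to0$ for every $K$.

Until the last paragraph of the proof, take $\ell_*$ as the unit of length. Then, for every $K$,
\begin{equation}\label{closed}
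E\sum_{d(\lambda)>1/K,\ \partial U\subset B(0,K)}|Q_\lambda(1)|^2\to0 .
\end{equation}
In Steps 2--4 we find a subsequence and $a\in{\mathbb C}$ such that, for each fixed $\ell$-triangle $b$,
\begin{equation}\label{lin}
\sup_{d(\lambda)>10\ell}\Big|Q_\lambda(b)+a\oint_{\partial b}1_U\,dz\Big|\to0\quad\text{in probability.}
\end{equation}
By the global sign symmetry it suffices to treat components $U$ on the plus side of $L$. The auxiliary length $h$ tends to zero after the limit along the sequence.

\medskip\noindent\emph{Step 2: a corridor.}
Orient $\partial b$ counterclockwise. At a dyadic resolution $h$, paint plus the parallel curve $5h$ to its left, and minus the one $5h$ to its right. This produces a plus chain and a minus chain. Divide the strip of half-width $10h$ along each side into boxes of length $100h$, made of $h$-triangles.

In each box let $\gamma$ be the right boundary of the cluster of the plus chain. With the signs in (P3) exchanged, seal the middle transversal from the minus chain to $\gamma$, at resolution $\varepsilon h$. By (\ref{line}), (P2) and (P3), for a small fixed $\varepsilon$ there is probability at least $1/2$ that $\gamma$ is then the only wall running the length of the box between the chains. Call such a box a \emph{gate}. The whole construction has dependence range $Ch$ and locally bounded density. We perform it periodically, and in rotated form on the different sides.

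Exactly one wall between the chains runs from each gate to the next. Call it the \emph{main wall}. Let $X_j$ be the sum of $Sw_x$ over the points $x$ in the $j$th box that have $R_x\le h$, lie within $S$ of the main wall, and are joined to the left edge of the strip off the $\rho$-neighborhood of that wall. A joining path that passes two gates can be diverted to the left edge between them, since no part of the main wall lies to its left there. So $X_j$ is determined by the configuration out to the second gate on each side, a distance with exponential tails in units of $h$. Also $|X_j|$ is at most a bounded sum of variables $M_{b'}$ for $h$-triangles, so $\|X_j\|_2\le Ch$.

Truncating the distance to the gates gives a weak law of large numbers. By (W3) the mean of $X_j$ is proportional to the unit tangent of the side, with one bounded coefficient for all six directions. Pass to subsequences along which this coefficient converges, first for each $h$ and then as $h\to0$. We obtain $a\in{\mathbb C}$ such that the sum of the $X_j$ from $u$ to $v$ along $\partial b$ tends in probability to $a(v-u)$. The convergence is uniform in $u,v$, by the $L^2$ bound on $\sum|X_j|$ over short intervals.

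\medskip\noindent\emph{Step 3: one crosscut.}
A component $I$ of $U\cap\partial b$, from $u$ to $v$, divides $U$ into two parts. Let $U_I$ be the part on its left. We claim that for fixed $\theta'>0$,
\begin{equation}\label{pocket}
Q_\lambda(U_I)+a(v-u)\to0
\end{equation}
in probability, uniformly over $d(\lambda)>10\ell$ and $|u-v|\ge\theta'$.

Let $\theta_0=h^{1/3}$, and let $\theta_0\ll\theta_1\ll\theta_2$ be dyadic roundings of sufficiently small powers of $h$. By (\ref{onearm}), (\ref{line}) and Lemmas \ref{simple}(a) and \ref{squeeze}(a), the following hold for all these $\lambda$ and $I$ with probability tending to one.
\begin{itemize}
\item $L$ stays $10\theta_2$ away from the corners of $b$, and $25h$ away from the points of $I$ farther than $\theta_0$ from its ends.
\item For every $w\in\partial b$, $N(w;3\theta_0,\theta_1)\le2$ and $A(w;2\theta_1,\theta_2)$ is simple.
\item Every stretch of the corridor of length $\theta_0$ contains several gates.
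\end{itemize}
Move from the middle of $I$ toward its ends in steps of $h$, along grid points, to the first points $u_1,v_1$ within $22h$ of $L$. Perform the operations of Step 2 only along $[u_1,v_1]$, and then paint $B(u_1,30h)$ and $B(v_1,30h)$ minus. For fixed $h$ there are finitely many choices, each with bounded density. So by (\ref{closed}) and (\ref{onearm}), the closed sums of all macroscopic pairs near $b$ tend to zero in probability in all these modified configurations.

Let $L_I$ be the arc of $L$ that faces $U_I$. The annulus $A(u;3\theta_0,\theta_1)$ originally had two wall crossings, one from $L_I$ and one from the rest of $L$, and $I$ ran in its plus sector. Between $L_I$ and the plus chain no spin in this annulus has decreased. There is thus no minus crossing there, and the plus side of $L_I$ is joined to the plus chain. Its minus side is joined to the minus chain by the painted disc. The same holds at $v$.

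Consequently $L_I$ and the main wall separate the same two clusters, so they lie on one loop $L'$. It has no other part outside $B(u,\theta_1)\cup B(v,\theta_1)$, because $L_I$ and the main wall are the only crossings of the two annuli available to it. Let $\lambda'=(L',U^*)$, where $U^*$ contains the left edge of the strip.

Let $W$ be the union of the $\theta_2$-triangles meeting $B(u,\theta_2)\cup B(v,\theta_2)$. Outside $W$ and the strip, $U^*$ and $U_I$ coincide. Indeed, by Lemma \ref{simple}(c) a path in either of them that approaches $B(u,2\theta_1)$ or $B(v,2\theta_1)$ can be diverted to the strip before entering that disc, and the two obstacles agree along the diverted path. The values $w_x$ agree there as well when $R_x\le h$. The points with $R_x>h$ contribute a vanishing amount, by the bound on $\Delta_{b'}$. Inside the strip and outside $W$, the contribution to $Q_{\lambda'}(1)$ tends to $a(v-u)$ by Step 2.

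It remains to bound the contributions of $W$. For $\lambda'$, divide $W$ into maximal $\ell'$-triangles with $B(z',5\ell')$ at distance at least $40h$ from $\partial b$, stopping the subdivision at $\ell'=h$. Except for $O(1)$ triangles near $u_1,v_1$, each $M_{b'}$ equals its value in the original configuration or in the full corridor. For a given location of an end, these values sum to $O(\theta_2\log(1/h))$ in $L^2$, and there are $O(1/\theta_2)$ locations. The exceptional triangles give $O(h)$ in $L^2$ at each of $O(1/h)$ locations. The maximum over all locations is thus $O(\theta_2^{1/2}\log(1/h))$ in $L^2$, which tends to zero.

For $\lambda$, cover the $\theta$-neighborhood of $\partial b$ by maximal $\ell'$-triangles with $B(z',5\ell')$ disjoint from $\partial b$, stopping at $\ell'=S$. By independence and (\ref{onearm}),
\begin{equation}\label{collar}
E\sum_{b'}M_{b'}1\{N(z';6\ell',\ell)\ge1\}\le C_b\sum_{\ell'\le\theta}(\ell')^c\le C_b\,\theta^c .
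\end{equation}
By (\ref{dom}), the random sum in (\ref{collar}) with $\theta=3\theta_2$ bounds $|Q_\lambda(U_I\cap W)|$. Since $Q_{\lambda'}(1)\to0$, this proves (\ref{pocket}).

\medskip\noindent\emph{Step 4: summing over crosscuts.}
Fix a small $\theta$, and call $I$ \emph{essential} if both parts of $U\setminus I$ leave the $\theta$-neighborhood of $\partial b$. For small $\theta'$, with probability close to one all essential crosscuts have $|u-v|\ge\theta'$. A short essential crosscut is excluded by Lemma \ref{simple}(a),(c). If instead $I$ is nearly all of $\partial b$, then $L$ meets $\partial b$ at most in a short arc. It either penetrates deep into $b$, contrary to (\ref{line}), or fails to, contrary to Lemma \ref{squeeze}(a). In particular each pair has $O(1/\theta')$ essential crosscuts.

The components of $U\setminus\partial b$ form a tree whose edges are the crosscuts. The essential ones form the subtree spanning the components that leave the $\theta$-neighborhood. Therefore
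\[
1_{b\cap U}=\sum_{I\text{ essential}}1_{U_I}-k1_U+f,
\]
where $k=O(1/\theta')$, and $f$ takes values in $\{0,\pm1\}$, is constant on each component, and is supported in that neighborhood. The term $Q_\lambda(f)$ is controlled by (\ref{collar}), and $Q_\lambda(1)\to0$. Away from the corners, every point of an inessential crosscut is within $C\theta$ of $L$. By (\ref{onearm}) these crosscuts lie in a set of expected length $O(\theta^c)$. Summing (\ref{pocket}) and letting $\theta\to0$ proves (\ref{lin}).

\medskip\noindent\emph{Step 5: $a=0$.}
For this step let $D$ be an equilateral triangle centered at $0$, marked at its corners, with sides parallel to the tilings. Let $D'$ be a slightly smaller concentric one that is a union of tiles. Put $\Psi_j=S\sum_{x\in D'}\psi_j(x)$. By (W2), $\Psi_1=\bar\tau\Psi_0$. By rotation and (W3), $\Psi_1=\tau\Psi_0$. Hence $\Psi_0=0$.

Divide $D'$ into small $\ell$-triangles $b$ with centers $z$, and consider under $P_0$ the variables
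\[
S\sum_{x\in b}w_x(L,a_0)+a\oint_{\partial b}1_{U_0}\,dz .
\]
Each is at most $M_b+C\ell$ in modulus. Let $d$ be half the distance from $D'$ to $\partial D$. If $A(z;6\ell,d)$ is simple, then by Lemma \ref{simple}(c) the variable is zero or agrees, up to $2\Delta_b$, with a term of (\ref{lin}) for the full-plane configuration. On this event it tends to zero in $L^1$. The other triangles contribute at most $C\ell^{-2}\ell^{1+c}\ell$ in expectation. Letting $\ell\to0$ and using Lemma \ref{orth} and (\ref{H0}), we get $a\oint_{\partial D'}H_0\,dz\to0$.

By symmetry $\int_{\partial D'}H_0\,|dz|$ equals the side length of $D'$. By Lemma \ref{defect}(b), $H_0$ is small on the side opposite $a_0$ when $D'$ is close to $D$. The unit tangents of the other two sides both have component $1/2$ in a common direction. So $\oint H_0\,dz$ stays away from zero, and $a=0$.

\medskip\noindent\emph{Step 6: return to the original scale.}
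Fix a $1$-triangle $b$ and a dyadic $\varepsilon>0$. We show that $e_{>\varepsilon}(1)\to0$. By (\ref{dom}), (\ref{onearm}) and independence, the pairs with $d(\lambda)>K$ contribute at most $CK^{-c}$. Let $\|Q(f)\|$ be the $\ell^2$ norm over the pairs with $\varepsilon<d(\lambda)\le K$ that have a point in $b$. By (\ref{lin}) with $a=0$ and (\ref{dom}), applied to small subtriangles, $\|Q(b)\|\to0$ in probability.

To get convergence in $L^2$, tile by $h$-triangles with $h<\varepsilon/10$. Let $W_1,W_2$ be the unions of those within $10h$ of $\partial b$, inside and outside $b$. Let $Z_1,Z_2$ be the sums of $M_{b'}$ over the remaining ones within $2K$ of $b$, inside and outside. Since $Q(b)=Q(1)-Q(b^c)$,
\[
\|Q(b)\|\le\min(Z_1,Z_2)+\|Q(1)\|+\|Q(W_1)\|+\|Q(W_2)\| .
\]
The variables $Z_1,Z_2$ are independent and bounded in $L^2$, so their minimum is bounded in $L^3$. The second term tends to zero in $L^2$ by (\ref{closed}). By Lemma \ref{bounds}, $\limsup\mathcal E(W_j,W_j)\le Ch$. Thus $\limsup E\|Q(b)\|^2\le Ch$. Let $h\to0$ and $K\to\infty$.

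In the original units we have shown that $e_{>\varepsilon\ell_*}(\ell_*)\to0$. For fixed $\ell$, (\ref{mass}) and Lemma \ref{bounds} give
\[
e_{>\varepsilon\ell_*}(\ell)\le e_{>\varepsilon\ell_*}(\ell_*)+C\varepsilon+C(S/\ell_*)^c .
\]
Since $\varepsilon$ is arbitrary, $\|Y_b\|_2\to0$ for triangles of every fixed size. Iterating (\ref{rec}) and using $\mu\le C$ gives $\mu(\ell)\to0$.
\end{proof}

\subsection{Conclusion of the proof}\label{end}
Defects at points of $B(x,r)$ can be coupled so that the walls agree outside $B(x,2r)$. If a surrounding annulus has only one crossing, they all give the same $J$. By Lemma \ref{defect}(a), along a subsequence $F$ converges locally uniformly in $D$ to a continuous function $\Phi$. We show that $\Phi$ is holomorphic.

For a small dyadic $r$, couple in this way the six defects $z_i=x+r\zeta^i$, $0\le i\le5$. Then $\sum_i\zeta^iF(z_i)=EY$, where $Y=\sum_i\zeta^i\tau^{J(z_i)}$. Let $S_k=4r\Lambda^{k+1}$, and choose $s_k$ and $p_0$ by Lemma \ref{nondeg} with $\varepsilon=1/(4\Lambda)$. Let $\nu$ be the first $k\ge0$ such that $A(x;s_k,S_k/2)$ has one crossing, or three crossings with $\min p\ge p_0$. These conditions are independent for different $k$. By Lemma \ref{defect}(a) we can fix $\Lambda$ so large that each fails with probability at most $1/(2\Lambda)$.

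Suppose $\nu=k$. Then $Y=0$ unless $T_x^*$ occurs at scale $S_k$, since otherwise $J$ does not depend on the connections inside. For a crossing $\gamma$, let $j_i(\gamma)\in\{0,1,2\}$ be the position, counterclockwise from $\gamma$, of the crossing joined to $z_i$. Define
\[
o^{(k)}_x(\gamma)=1\{\min p\ge p_0\}\,E\Big[1\{\nu\ge k\}\sum_i\zeta^i\tau^{j_i(\gamma)}\ \Big|\ \omega\text{ outside }B(x,s_k-\rho)\Big].
\]
Then $E[Y;\nu=k]=E_D^x[o_x^{(k)}(\gamma^0);T_x^*]$. The event $\nu\ge k$ is independent of the conditioning, so $|o_x^{(k)}|\le6(2\Lambda)^{-k}$. Properties (W2) and (W3) follow from the definition. Hence $p_0(2\Lambda)^ko^{(k)}/6$ is a weight at scale $S_k$. Let $\mu_k$ be its function $\mu$.

Let $b$ be any translate of an $\ell$-triangle, at distance at least $10\ell$ from $\partial D$, and let $k_0$ be the largest $k$ with $S_k\le\ell$. Write $\int_b$ for the Riemann sum over centers of faces of $\delta\T_0$. It is an average, over translations of the tilings, of Riemann sums over centers of $S_k$-triangles. Apply Lemma \ref{orth} to each translation and bound the sum by $M_b$ for the translated triangle. The mismatch between the two triangles involves $O(1/S_k)$ points, each within $S_k$ of $L$ with probability $O(S_k^c)$. Since $(S_k/r)(2\Lambda)^{-k}\le C2^{-k}$,
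\[
\Big|\frac1r\int_b\sum_i\zeta^iF(x+r\zeta^i)\Big|
\le C_b\sum_{k\le k_0}2^{-k}\big(\mu_k(\ell)+S_k^c\big)+C_b2^{-k_0}+o(1).
\]
Let $\delta\to0$ and then $r\to0$. The right side tends to zero by Lemmas \ref{bounds} and \ref{vanish} and dominated convergence. The left side tends to $3|\oint_{\partial b}\Phi\,dz|$. By Morera's theorem $\Phi$ is holomorphic.

By Lemma \ref{defect}(b), the limit of $H_j$, which is harmonic, tends to zero on the closed arc opposite $a_j$. By reflection $\Phi$ extends continuously to $\partial D$. It sends $a_j$ to $\tau^j$, and each arc into the corresponding side of the triangle with vertices $1,\tau,\tau^2$. By the argument principle it is the conformal map onto this triangle.

Finally let $z$ approach $a_*$ in (\ref{H0}). By (\ref{onearm}) and Lemma \ref{squeeze}(a), outside an event of small probability $L$ avoids neighborhoods of $a_0$ and $a_*$, and either touches $[a_0,a_*]$ or stays $2\rho$ away from it. In the first case $z\notin U_0$, and in the second $z\in U_0$. Now $L$ touches this arc exactly when a minus path joins it to $[a_1,a_2]$. By sign symmetry, the probability of a plus-crossing tends to $|\Phi(a_*)-1|/|\tau-1|$. This equals $F_C(\eta)$ by the Schwarz--Christoffel formula. The limit does not depend on the subsequence, so Theorem \ref{block} is proved. \qed

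\section{Proofs of Theorems \ref{maj} and \ref{hex}}
\noindent{\bf Proof of Theorem \ref{maj}.}
One update replaces each spin by the majority of itself and its six neighbors. This map is increasing and odd, and it commutes with the isometries of $\T$. So $\sigma^n$ is a block model of range $n$, with $\omega=\sigma^0$. \qed

\bigskip
For the second model we need one more lemma. Call a hexagon of $\Hx$ \emph{ambiguous} if the sign changes at least four times around it.

\begin{lemma}\label{amb}
A given hexagon is ambiguous at time $t$ with probability at most $(1+t)e^{-t}$.
\end{lemma}

\begin{proof}
A spin that agrees with both of its neighbors on the hexagon cannot flip, so the number of sign changes never increases. If this number is at least four, some spin disagrees with both of those neighbors. It flips at rate one, which lowers the number by two. At most two such decreases are needed.
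\end{proof}

\noindent{\bf Proof of Theorem \ref{hex}.}
Adding the set $\T_0$ of hexagon centers to $\Hx$ gives a triangular lattice. Give the centers independent fair spins that never change. Let $\omega_u$ consist of the initial spin and two rate one Poisson processes $\Pi_u^\pm$. At a point of $\Pi_u^\pm$, the spin at $u\in\Hx$ becomes $\pm1$ if that is the majority sign of its three neighbors, and is otherwise unchanged. This is the required dynamics. The state is increasing in the initial spins and in $\Pi^+$, and decreasing in $\Pi^-$. Harris' inequality gives positive association. The involution reverses the spin and exchanges the two processes.

Let $t_0=3\log(1/\delta)$. Compute each spin at time $t_0$ using only the clocks within $\delta^{-1/3}$ lattice units of it. This is a block model of range at most $\delta^{-1/2}$. An influence travels $n$ steps to a given site by time $t_0$ with probability at most $(6t_0)^n/n!$. So w.h.p.\ the block model agrees with $\sigma^{t_0}$ on any fixed bounded region. By Lemma \ref{amb}, w.h.p.\ that region contains no ambiguous hexagon. A path of constant sign through a center can then be rerouted along its hexagon, inside $\Hx$.

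Take a polygon slightly longer and thinner than $D$, such that each of its crossings passes two fixed polygonal transversals and crosses $D$ between them. By Theorem \ref{block}, at time $t_0$ it is crossed by a self-avoiding plus path in $\Hx$ with limiting probability as close to $F_C(\eta)$ as we wish. Fix a small $\theta$. By (\ref{line}), for $\theta'\ll\theta$, with probability close to one $N(w;\theta',\theta)\le2$ at all points $w$ of the transversals. Where the path meets a transversal, its two arms are then joined by a plus path in this annulus. So the meeting point lies on a plus loop of $\Hx$.

Every site of the two loops, and of the path between them, has at least two plus neighbors in this set. As with the barbells of \cite{cns}, none of these spins ever flips. Thus $D$ has a plus-crossing at all times in $[t_0,\infty]$, and the lower limit of the crossing probability is at least $F_C(\eta)$.

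The same argument gives a permanent minus path separating the two arcs, with probability at least $1-F_C(\eta)-o(1)$. Since $\Hx$ is planar, such a path excludes a plus-crossing. \qed

\begin{thebibliography}{99}
\bibitem{bn} J. van den Berg and P. Nolin, On the four-arm exponent for 2D percolation at criticality, in \emph{In and Out of Equilibrium 3}, Birkh\"auser (2021).
\bibitem{camia} F. Camia, Universality in two-dimensional enhancement percolation, arXiv:0712.3412.
\bibitem{cn} F. Camia and C. M. Newman, The percolation transition in the zero-temperature Domany model, arXiv:math/0308124.
\bibitem{cns} F. Camia, C. M. Newman and V. Sidoravicius, Cardy's formula for some dependent percolation models, arXiv:cond-mat/0111293.
\bibitem{cns2} F. Camia, C. M. Newman and V. Sidoravicius, A particular bit of universality: scaling limits of some dependent percolation models, arXiv:math/0308112.
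\bibitem{cardy} J. L. Cardy, Critical percolation in finite geometries, \emph{J. Phys. A} {\bf 25} (1992), L201--L206.
\bibitem{cl} L. Chayes and H. K. Lei, Cardy's formula for certain models of the bond-triangular type, \emph{Rev. Math. Phys.} {\bf 19} (2007).
\bibitem{feng} Y. Feng, A heuristic derivation of Cardy's formula for the high-temperature Ising model, arXiv:2611.35535.
\bibitem{hn} C. D. Howard and C. M. Newman, The percolation transition for the zero-temperature stochastic Ising model on the hexagonal lattice, \emph{J. Stat. Phys.} {\bf 111} (2003).
\bibitem{kko} T. Kamae, U. Krengel and G. L. O'Brien, Stochastic inequalities on partially ordered spaces, \emph{Ann. Probab.} {\bf 5} (1977), 899--912.
\bibitem{ks} M. Khristoforov and S. Smirnov, Percolation and $O(1)$ loop model, arXiv:2111.15612.
\bibitem{kt} L. K\"ohler-Schindler and V. Tassion, Crossing probabilities for planar percolation, \emph{Duke Math. J.} {\bf 172} (2023), 809--838.
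\bibitem{nns} S. Nanda, C. M. Newman and D. L. Stein, Dynamics of Ising spin systems at zero temperature, in \emph{On Dobrushin's Way}, Amer. Math. Soc. (2000).
\bibitem{openai} OpenAI, Cardy's formula for critical Poisson--Voronoi percolation, preprint, September 23, 2026, github.com/openai/math.
\bibitem{ss} O. Schramm and S. Smirnov, On the scaling limits of planar percolation, with an appendix by C. Garban, \emph{Ann. Probab.} {\bf 39} (2011), 1768--1814.
\bibitem{smirnov} S. Smirnov, Critical percolation in the plane: conformal invariance, Cardy's formula, scaling limits, \emph{C. R. Acad. Sci. Paris} {\bf 333} (2001), 239--244.
\bibitem{tv} V. Tassion and H. Vanneuville, Noise sensitivity of crossings for high temperature Ising model, preprint (2025).
\end{thebibliography}

\end{document}
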